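\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{MainThm}{Theorem}
\newtheorem*{CorA}{Corollary A}
\newtheorem*{CorB}{Corollary B}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rhobar}{\overline{\rho}}
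\newcommand{\chibar}{\overline{\chi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Spec}{Spec}

\title{Logarithmic bounds for mod $2$ Selmer groups over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Selmer group of an irreducible modular representation $\rhobar:G_F\to\SL_2(\overline{\F}_2)$, where $F$ is any totally real field. The bound is logarithmic in the level and in the discriminant of $F$, and it does not depend on the size of the image of $\rhobar$. The proof shows that a Selmer group of dimension $s$ forces about $2^s$ congruent Hilbert eigenforms. For modular abelian varieties with real multiplication and a non-solvable residual representation at $2$, we deduce the rank bound predicted by the conjecture of Birch and Swinnerton-Dyer, with a constant independent of both the dimension and the base field.
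\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The conjecture of Birch and Swinnerton-Dyer and the explicit formula together predict that the rank of an abelian variety over a number field is at most an absolute constant times the logarithm of the conductor of its $L$-function, cf.\ \cite{Mestre}. For elliptic curves a bound of this shape follows from a $2$-descent, cf.\ \cite{BK}. Descent works in every dimension \cite{OT}, but it passes through the class group of a division field, and the constant it gives grows exponentially with the dimension. This loss already occurs for an abelian variety $A$ with real multiplication. One then has to bound the first cohomology of the two-dimensional representation $A[\lambda]$, and for $\lambda|2$ the field cut out by this representation can have degree about $8^{\dim A}$.

In this paper we remove the loss by means of the $2$-adic Taylor--Wiles method. That method was developed by Khare and Wintenberger \cite{KW} and by Kisin \cite{Kisin} for residual representations with non-solvable image. Allen \cite{Allen} treated the dihedral case by combining it with the strategy of Skinner and Wiles \cite{SW}. More recently, Thorne \cite{ThorneFM} proved potential modularity of ordinary, potentially crystalline representations of weight two with no residual hypothesis, and the odd regular case of the $2$-adic Fontaine--Mazur conjecture for $\GL_2$ over $\Q$ has been announced \cite{OAI}. These works show that a given Galois representation is modular, or potentially so. We use the method instead to count modular forms, and obtain the following theorem.

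\begin{MainThm}
Let $F$ be a totally real field of degree $d$ and discriminant $D_F$. Let $\fn$ be an ideal of $\cO_F$ prime to $2$, let $\omega$ be the number of its prime factors, and let $S$ be the set of places dividing $2\fn\infty$. Let
\[ \rhobar:G_{F,S}\longrightarrow\SL_2(\overline{\F}_2) \]
be a continuous irreducible representation.
\begin{enumerate}
\item Suppose that $\rhobar$ has non-solvable image, and that $\rhobar\cong\rhobar_\pi$ for a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ whose conductor away from $2$ divides $\fn$. Then
\[ \dim H^1(G_{F,S},\rhobar)\le 3\log_2 D_F+2\log_2\Nm\fn+6\omega+14d+4. \]
If $d$ is even, the right side can be replaced by $\frac32\log_2D_F+\log_2\Nm\fn+3\omega+5d+4$.
\item Suppose that $\rhobar$ has solvable image, and that its Artin conductor away from $2$ divides $\fn$. Then, for an absolute constant $C$,
\[ \dim H^1(G_{F,S},\rhobar)\le C\log(2d^dD_F\Nm\fn). \]
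\end{enumerate}
\end{MainThm}

Neither bound involves the field of definition of $\rhobar$. There is no condition on $\rhobar$ at the places above $2$ or $\infty$, and none on the weight of $\pi$ or on its level at $2$. In part (2) the representation $\rhobar$ is dihedral. We allow it to be induced from a CM extension in which every place above $2$ splits, which is the case excluded in \cite{Allen}.

The theorem has limits. We prove nothing for reducible $\rhobar$. The determinant has to be trivial, since the argument finds $\rhobar$ inside its own adjoint representation. Modularity is an assumption in part (1), although it is known when $F=\Q$ \cite{KW,Kisin}. The factor $d^d$ in part (2) comes from the choice of an auxiliary field and an auxiliary prime, and we have not been able to remove it.

There are two applications, both proved in \S\ref{Applications}.

\begin{CorA}
Let $A$ be a modular abelian variety of dimension $g$ over a totally real field $F$ of degree $d$, with multiplication over $F$ by the integers of a totally real field $K$ of degree $g$. Let $\mathfrak{f}_A$ be the conductor of $A$, and let $\mathbf{N}=D_F^{2g}\Nm\mathfrak{f}_A$ be the conductor of $L(A,s)$. Let $\lambda$ be a prime of $K$ above $2$.
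\begin{enumerate}
\item If $G_F$ acts on $A[\lambda]$ with non-solvable image, then $\rank A(F)\le 11\log_2\mathbf{N}$.
\item If $A[\lambda]$ is absolutely irreducible, then $\rank A(F)\le C(\log\mathbf{N}+gd\log d)$ for an absolute constant $C$.
\end{enumerate}
\end{CorA}

\begin{CorB}
Let $\rhobar$ be as in the theorem, and let $M/F$ be the extension that it cuts out. Then $\dim\Hom_{\Gal(M/F)}(\mathrm{Cl}(M),\rhobar)$ exceeds the bound of the theorem by at most $37$.
\end{CorB}

\subsection*{Strategy}

In characteristic $2$ the Frobenius twist $W$ of $\rhobar$ is a quotient of $\Ad^0\rhobar$. Selmer classes for $\rhobar$ therefore give tangent vectors to deformation rings. This observation is due to Dummigan \cite{Dummigan}, who used it in his work on Watkins' conjecture. A zero-dimensional complete intersection of embedding dimension $s$ has length at least $2^s$. So one expects $s$ independent Selmer classes to produce about $2^s$ eigenforms lifting $\rhobar$. The total number of eigenforms is polynomial in the level and the discriminant, and a logarithmic bound for $s$ results.

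In the non-solvable case we carry this out without a modularity lifting theorem and without local deformation rings. We make the group $(\Z/2^n\Z)^s$ act freely on a space of mod $2$ modular forms, with rank at most the number $h$ of forms at the original level. We arrange that its augmentation ideal maps into the \emph{square} of the maximal ideal of the Hecke algebra. Comparing two multiplicities as $n\to\infty$ then gives $2^s\le h$.

The obstacle is that $W$ has no local cohomology at a Taylor--Wiles prime. However, $\Ad^0\rhobar$ is a non-split extension of $W$ by the scalars. After lifting a class from $W$ to $\Ad^0\rhobar$, we can detect it through its scalar component, and by reciprocity it then obstructs deformations of the determinant. We therefore let the determinant vary globally while fixing it at the places of $S$, a device taken from \cite{KW}. The group $(\Z/2^n\Z)^s$ acts through the centre of $\GL_2$.

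In the dihedral case the extension splits and this argument fails. We count the characteristic zero points of a nearly ordinary deformation ring instead. Allen's work shows that the ring is finite and that its points are modular, and a theorem of Newton and Thorne \cite{NT} shows that each point has multiplicity one. To avoid Allen's condition on CM extensions, we impose a Steinberg condition at one small auxiliary prime. Thorne \cite{ThorneRed} used Steinberg places in the same way to shrink the reducible locus.

\subsection*{Outline}

Section \ref{DefTheory} proves two inequalities between multiplicities and sets up the deformation ring for the dihedral case. Section \ref{ModForms} counts quaternionic modular forms and constructs the free modules. Section \ref{Cohomology} finds the auxiliary primes. Section \ref{Promodularity} adapts Allen's promodularity theorem, and \S\ref{Main} proves the theorem and its corollaries. Part (1) of the theorem uses only Lemma \ref{Patch} and \S\S\ref{ModForms}--\ref{Cohomology}.

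\subsection*{Notation and conventions}

We use the normalizations of \cite{Allen}, and cite that paper by the numbering of its arXiv version. Throughout, $F$ is totally real of degree $d$, and $\Nm$ is the absolute norm. A set of places $S$ is always finite and contains the places dividing $2\infty$. We write $S_f$ for its finite places, $G_{F,S}$ for the Galois group of the maximal extension unramified outside $S$, and $G_v$ for a decomposition group at $v$. For $v|2$ we put $d_v=[F_v:\Q_2]$. We fix a place $v_0$ of $F$ above $3$. The $2$-adic cyclotomic character is $\epsilon$.

We let $E/\Q_2$ be a finite extension with integers $\cO$, uniformizer $\varpi$ and residue field $\F$, and we enlarge it as needed. In particular, $\F$ contains the matrix entries and the eigenvalues of $\rhobar$. Let $V=\F^2$ be the space of $\rhobar$, and let $M/F$ be the extension cut out by $\rhobar$. By Dickson's classification, the image of $\rhobar$ is either dihedral of twice odd order or conjugate to the simple group $\SL_2(\F_{2^r})$ for some $r\ge2$. The strict Selmer group of an $\F[G_{F,S}]$-module $Y$ is
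\[ \Sel_S(Y)=\ker\Big(H^1(G_{F,S},Y)\longrightarrow\bigoplus_{v\in S}H^1(G_v,Y)\Big). \]

Write $Z\subset\Ad^0\subset\Ad=\End(V)$ for the scalars and the trace zero endomorphisms, and put $W=\Ad^0/Z$. If $\langle\,,\rangle$ is the determinant pairing on $V$, then $x\mapsto\langle x,\cdot\rangle x$ induces an equivariant, Frobenius-semilinear bijection $V\to W$. Hence
\[ \dim\Sel_S(V)=\dim\Sel_S(W). \]
The embedding dimension of a Noetherian local ring $A$ is $\edim A$.

\section{Deformation Theory}\label{DefTheory}

The first subsection contains the two forms of the inequality $2^s\le h$. The other two subsections are needed only in the dihedral case.

\subsection{Some commutative algebra}

Let $\Lambda=\F[[t_1,\dots,t_s]]$, and let
\[ \Lambda_n=\Lambda/(t_1^{2^n},\dots,t_s^{2^n})\cong\F[(\Z/2^n\Z)^s]. \]

\begin{lem}\label{Patch}
Suppose that for each $n\ge1$ we are given a non-zero free $\Lambda_n$-module $M_n$ of rank at most $h$, and a commutative local $\Lambda_n$-subalgebra $T_n\subseteq\End_{\Lambda_n}(M_n)$ such that $t_1,\dots,t_s\in\fm_{T_n}^2$. Then $2^s\le h$.
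\end{lem}

\begin{proof}
After passing to a subsequence, we may assume that $M_n=\Lambda_n^r$ with $1\le r\le h$ fixed. For $k\le n$, let $T_{n,k}$ be the image of $T_n$ in the finite ring $\mathrm{M}_r(\Lambda_k)$. A diagonal argument gives subalgebras $T'_k\subseteq\mathrm{M}_r(\Lambda_k)$, each equal to $T_{n,k}$ for infinitely many $n$, such that $T'_{k+1}$ surjects onto $T'_k$. Their limit $T$ is a commutative local $\Lambda$-subalgebra of $\mathrm{M}_r(\Lambda)$, and so it is finite over $\Lambda$. The ideal $\fm_T^2$ is closed and surjects onto each $\fm_{T'_k}^2$. It therefore contains $t_1,\dots,t_s$.

The module $N=\Lambda^r$ is finite over $T$ of dimension $s$. Let $e\ge1$ be its multiplicity with respect to $\fm_T$. As $k\to\infty$,
\[ r\binom{k+s-1}{s}=\dim_\F N/\fm_\Lambda^kN\ge\dim_\F N/\fm_T^{2k}N\ge(e+o(1))\frac{(2k)^s}{s!}. \]
Hence $r\ge2^s$.
\end{proof}

\begin{lem}\label{Bezout}
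Let $P$ be a flat, complete, Noetherian local $\cO$-algebra with residue field $\F$, and put $b=\edim(P/\varpi)-\dim(P/\varpi)$. Let $A$ be a power series ring over $P$ in finitely many variables, and let $R=A/(f_1,\dots,f_m)$ with $f_i\in\fm_A$ and $m\le\dim A-1$. If $R$ is finite over $\cO$ and $R[1/2]$ is reduced, then
\[ \dim_ER[1/2]\ge2^{\,\edim(R/\varpi)-b}. \]
\end{lem}

\begin{proof}
Put $\overline{A}=A/\varpi$. Since $R/\varpi$ is Artinian, we have $m=\dim\overline{A}$, and the $f_i$ form a system of parameters of $\overline{A}$. Let $e$ be its multiplicity.

The linear parts of the $f_i$ in $\overline{A}$ span a space of dimension $\edim\overline{A}-\edim(R/\varpi)$. After an invertible linear substitution, at least $\edim(R/\varpi)-b$ of the $f_i$ therefore lie in $\fm_{\overline{A}}^2$. The multiplicity of a system of parameters is at least the product of the orders of its members, by \cite[Theorems 14.9 and 14.12]{Matsumura}. So $e\ge2^{\,\edim(R/\varpi)-b}$.

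Let $K$ be the Koszul complex of the $f_i$ over $A$. Its terms are $\cO$-flat and its homology is finite over $\cO$. Hence $K\otimes\F$ and $K\otimes E$ have the same Euler characteristic. By Serre's theorem \cite[\S4.7]{BH}, the first of these is $e$. The second is
\[ \sum_{\mathfrak p}[\kappa(\mathfrak p):E]\,\chi(K_{\mathfrak p}), \]
where $\mathfrak p$ runs over the points of $R[1/2]$. By the same theorem, $\chi(K_{\mathfrak p})$ is either zero or the multiplicity of a system of parameters. In both cases it is at most the length of $R_{\mathfrak p}$, which is $1$. Thus $e\le\dim_ER[1/2]$.
\end{proof}

\subsection{Local deformation rings}\label{LocalRings}

In this subsection and the next we assume that
\begin{itemize}
\item[-] $\rhobar$ is induced from a character $\chibar$ of a quadratic extension $L/F$;
\item[-] $\rhobar|_{G_v}$ is reducible for every $v|2$;
\item[-] $\fq\nmid6$ is a prime of $F$ that splits completely in $M$;
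\item[-] $S$ contains $\fq$, $v_0$ and the places where $\rhobar$ ramifies.
\end{itemize}
Let $S_0$ be the set of places dividing $2\fq\infty$. For $v\in S_0$, let $R_v^\square$ be the universal ring for lifts of $\rhobar|_{G_v}$ with determinant $\epsilon$. We define a reduced $\cO$-flat quotient $R_v$ of it.

For $v|\infty$ we take the ring of odd lifts, which has relative dimension $2$ \cite[Proposition 1.5.6]{Allen}. For $v=\fq$ we take the closure of the characteristic zero lifts that are extensions of $1$ by $\epsilon$. It has relative dimension $3$ \cite[Proposition 1.5.4]{Allen}.

For $v|2$, choose a quotient character $\chibar_v$ of $\rhobar|_{G_v}$, and let $\chi_v$ be its Teichm\"uller lift. Let $\mathcal{L}_v\subseteq\mathbb{P}^1_{R_v^\square}$ be the closed subscheme of $G_v$-stable lines such that inertia acts on the quotient by $\chi_v$.

\begin{lem}
The map $\mathcal{L}_v[1/2]\to\Spec R_v^\square[1/2]$ is a closed immersion, and $\mathcal{L}_v[1/2]$ has an irreducible component of dimension at least $3+d_v$.
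\end{lem}

\begin{proof}
Choose $\sigma$ in the inertia group with $\epsilon(\sigma)\ne\chi_v(\sigma)^2$. After inverting $2$, the line is the image of $\rho(\sigma)-\chi_v(\sigma)$. So the map is a proper monomorphism, and hence a closed immersion.

The extension class of $\rhobar|_{G_v}$ lies in $H^1(G_v,\F(\chibar_v^{-2}))$. It lifts to $H^1(G_v,\cO(\epsilon\chi_v^{-2}))$: this follows from Kummer theory if $\chibar_v=1$, and from the vanishing of $H^2$ otherwise. Thus $\mathcal{L}_v[1/2]$ has a closed point. The upper triangular deformations of this point with determinant $\epsilon$ form a space of dimension at least $2+2d_v$, by the proof of \cite[Proposition 1.4.14]{Allen}. Moving the line adds one dimension. Fixing the quotient character on inertia imposes $d_v$ equations in characteristic zero.
\end{proof}

For $v|2$, we let $\Spec R_v$ be the reduced closure in $\Spec R_v^\square$ of one such component. Since $\mathcal{L}_v$ is proper, every geometric point of $\Spec R_v$ lifts to $\mathcal{L}_v$, including the points of characteristic $2$. All of the conditions $R_v$ are stable under conjugation by matrices that reduce to the identity.

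\subsection{Global deformations}\label{GlobalRing}

Let $R$ be the universal ring for deformations of the $G_{F,S}$-representation $\rhobar$ that have determinant $\epsilon$ and satisfy the condition $R_v$ at each $v\in S_0$. There is no condition at the other places of $S$.

\begin{prop}\label{Presentation}
The ring $R$ has a presentation $A/(f_1,\dots,f_m)$ as in Lemma \ref{Bezout}, with $m\le\dim A-1$ and $b\le6d+3$. Moreover, $\edim(R/\varpi)\ge\dim\Sel_S(V)$.
\end{prop}

\begin{proof}
Let $P=\widehat{\bigotimes}_{v\in S_0}R_v$. It is $\cO$-flat of relative dimension at least $3|S_0|$. Since the finite place $v_0$ lies in $S\smallsetminus S_0$, the Poitou--Tate sequence shows that
\[ H^2(G_{F,S},\Ad^0)\longrightarrow\bigoplus_{v\in S_0}H^2(G_v,\Ad^0) \]
is surjective. We apply the proof of \cite[Proposition 1.6.2]{Allen} with frames at $S_0$ only. The term $h^0(G_{F,S},(\Ad^0)^*(1))$ in that proof is the dimension of the cokernel of the corresponding map, so it does not appear here. We obtain
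\[ R[[y_1,\dots,y_{4|S_0|-1}]]\cong P[[x_1,\dots,x_g]]/(f_1,\dots,f_r),\qquad g-r\ge|S_0|-1. \]
Put $A=P[[x_1,\dots,x_g]]$. Setting the $y_i$ equal to zero presents $R$ by $r+4|S_0|-1\le g+3|S_0|\le\dim A-1$ equations.

The embedding dimension of $R_v/\varpi$ is at most $\dim Z^1(G_v,\Ad^0)$. This is at most $3$ for $v|\infty$, at most $6$ for $v=\fq$, and at most $6+3d_v$ for $v|2$. Hence
\[ b\le 3+\sum_{v|2}(3+3d_v)\le6d+3. \]

Finally, choose a basis of $V$ in which $\rhobar|_{G_L}$ is diagonal. The antidiagonal matrices form a direct summand of $\Ad$ that lies in $\Ad^0$ and is isomorphic to $W$. So $\Sel_S(W)$ embeds in the space of first order deformations that have trivial determinant and are trivial at each place of $S$. All of these deformations factor through $R$.
\end{proof}

\section{Modular forms}\label{ModForms}

In this section $d$ is even. We count modular forms on a definite quaternion algebra, and then add level structure at auxiliary primes.

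\subsection{Quaternionic forms}

Let $B$ be the quaternion algebra over $F$ ramified exactly at the infinite places, and identify $(B\otimes_F\A_F^\infty)^\times$ with $\GL_2(\A_F^\infty)$. For an open compact subgroup $U$, put
\[ X(U)=B^\times\backslash\GL_2(\A_F^\infty)/U(\A_F^\infty)^\times. \]
For a non-zero ideal $\fa$, let $U(\fa)\subseteq\GL_2(\widehat{\cO}_F)$ consist of the matrices that are upper triangular modulo $\fa$, and upper triangular unipotent modulo $v$ for $v=v_0$ and for each $v|2$.

\begin{lem}\label{Count}
\begin{enumerate}
\item For every $x\in\GL_2(\A_F^\infty)$, we have $B^\times\cap xU(\fa)(\A_F^\infty)^\times x^{-1}=F^\times$.
\item $|X(U(\fa))|\le2\,(3/2)^d\,D_F^{3/2}\,\Nm\fa\prod_{v|\fa}(1+\Nm v^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient of the intersection by $F^\times$ is discrete and compact, so it is finite. It embeds in a pro-$2$ subgroup of $\PGL_2(F_v)$ for $v|2$, and in a pro-$3$ subgroup of $\PGL_2(F_{v_0})$. It is therefore trivial.

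By Eichler's mass formula \cite[Chapter 26]{Voight}, divided by the class number of $F$, the mass of $X(\GL_2(\widehat{\cO}_F))$ is
\[ 2^{1-d}|\zeta_F(-1)|=\frac{2^{1-d}D_F^{3/2}\zeta_F(2)}{(2\pi^2)^d}\le\frac{2D_F^{3/2}}{24^d}. \]
By (1), $|X(U(\fa))|$ is this mass times the index of the image of $U(\fa)$ in $\PGL_2(\widehat{\cO}_F)$. That index is at most $4^d\,9^d\,\Nm\fa\prod_{v|\fa}(1+\Nm v^{-1})$.
\end{proof}

For the rest of this section, $\rhobar$ is as in part (1) of the theorem and $U=U(\fn)$. Put $a_v=\tr\rhobar(\Frob_v)$ for $v\nmid2\fn v_0$.

\begin{lem}\label{Occurs}
There is a non-zero function $f:X(U)\to\F$ such that $T_vf=a_vf$ for all $v\nmid2\fn v_0$.
\end{lem}

\begin{proof}
By the Jacquet--Langlands correspondence, $\pi$ gives an eigenform on $B^\times\backslash\GL_2(\A_F^\infty)$ with values in a lattice in an algebraic representation, as in \cite[\S2.1]{Allen}. Its $2$-adic central character $\psi$ satisfies $\det\rho_\pi=\psi\epsilon$, so $\psi\equiv1\pmod\varpi$. Scale the form to be non-zero modulo $\varpi$, reduce it, and take a non-zero coordinate. This gives a locally constant $\F$-valued function with eigenvalues $a_v$. It is invariant under the centre and, if we started from a newvector, under $U_v$ for all $v\nmid2$. The space of all such functions is a non-zero smooth representation of the pro-$2$ group $\prod_{v|2}U_v$ in characteristic $2$. It therefore has a non-zero fixed vector.
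\end{proof}

Among the generalized Hecke eigenspaces in the space of functions $X(U)\to\F$, consider those on which $T_v$ has eigenvalue $a_v$ for almost all $v$. We write $h(\rhobar)$ for the sum of their dimensions. Thus $1\le h(\rhobar)\le|X(U)|$.

\subsection{Auxiliary level and freeness}\label{AuxLevel}

Let $S$ be a set of places that contains those dividing $2\fn v_0\infty$, and such that the $S$-class group of $F$ is trivial. Put $F_S^\times=\prod_{v\in S_f}F_v^\times$. Let $K_n$ be the extension of $F$ generated by all $2^n$-th roots of $S$-units. It is a solvable Galois extension, unramified outside $S$, and it contains $\mu_{2^n}$.

Call a prime $q\notin S$ \emph{auxiliary of level $n$} if it splits completely in $K_n$ and $\rhobar(\Frob_q)$ has distinct eigenvalues. Let $Q$ be a finite set of such primes. With $k_q$ the residue field at $q$, put
\[ \Delta_Q=\prod_{q\in Q}k_q^\times/(k_q^\times)^{2^n}\cong(\Z/2^n\Z)^{|Q|}. \]
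Let $U_0(Q)\subseteq U$ consist of the elements that are upper triangular modulo each $q\in Q$. Let $U_Q$ be the kernel of the map $U_0(Q)\to\Delta_Q$ given by the lower right entry, and set
\[ Y_Q=B^\times\backslash\GL_2(\A_F^\infty)/U_QF_S^\times. \]
The $S$-class group is trivial and the $S$-units have trivial image in $\Delta_Q$, so
\[ (\A_F^\infty)^\times\big/F^\times F_S^\times\big(U_Q\cap(\A_F^\infty)^\times\big)\cong\Delta_Q. \]
Thus $\Delta_Q$ acts on $Y_Q$ through the centre, with quotient $X(U_0(Q))$. The action is free by Lemma \ref{Count}(1). Class field theory gives a surjection
\[ \Psi:G_{F,S\cup Q}\longrightarrow\Delta_Q \]
that is trivial on $G_v$ for every $v\in S$, including the infinite places.

Let $\T$ be the $\cO$-algebra generated by $\Delta_Q$ and the $T_v$ with $v\notin S\cup Q$, acting on functions $Y_Q\to\cO$. Let $\fm$ be the maximal ideal that kills the function $f$ of Lemma \ref{Occurs}. Since $\rhobar$ is absolutely irreducible, the Galois representations of the eigenforms in the support of $\fm$ glue to a lift
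\[ \rho_Q:G_{F,S\cup Q}\longrightarrow\GL_2(\T_\fm) \]
of $\rhobar$, with $\tr\rho_Q(\Frob_v)=T_v$ and $\det\rho_Q=\epsilon\Psi$; see \cite{Carayol} and \cite[\S2.4]{Allen}.

\begin{prop}\label{Free}
There is a $\T_\fm/\varpi$-module $M_Q$ that is free over $\F[\Delta_Q]$, of rank at least $1$ and at most $h(\rhobar)$.
\end{prop}

\begin{proof}
The comparison of levels below follows \cite[\S5]{KT}. For $q\in Q$, let $u_q$ be the Hecke operator of $\mathrm{diag}(\varpi_q,1)$, where $\varpi_q$ is a uniformizer. It is given by the same coset representatives at the levels $U_Q$ and $U_0(Q)$. The function $f$ is killed by $u_q^2-a_qu_q+1$. So the module that $f$ generates under the $u_q$ contains a common eigenvector, and each of its eigenvalues $\alpha_q$ is an eigenvalue of $\rhobar(\Frob_q)$. In particular, $\alpha_q\ne\alpha_q^{-1}$.

Localize the space of functions $Y_Q\to\F$ at $\fm$, and let $M_Q$ be the generalized eigenspace on which each $u_q$ has eigenvalue $\alpha_q$. It is a direct summand of a free module over the local ring $\F[\Delta_Q]$, so it is free. Its rank is the dimension of $N=M_Q^{\Delta_Q}$, which is a non-zero space of functions on $X(U_0(Q))$.

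On functions $X(U_0(Q))\to\F$, let $\sigma_q$ and $\Pi_q$ be the Iwahori--Hecke operators of
\[ \begin{pmatrix}0&1\\1&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&1\\\varpi_q&0\end{pmatrix}. \]
Then $\sigma_q^2=(\Nm q-1)\sigma_q+\Nm q=1$, $\Pi_q^2=1$, and $u_q=\sigma_q\Pi_q$. Hence $\sigma_qu_q\sigma_q=u_q^{-1}$. As $J$ runs over the subsets of $Q$, the spaces $(\prod_{q\in J}\sigma_q)N$ therefore lie in distinct generalized eigenspaces. It follows that $\prod_{q\in Q}(1+\sigma_q)$ is injective on $N$. This operator is the trace from level $U_0(Q)$ to level $U$, and it commutes with the $T_v$ for $v\notin S\cup Q$. So $\dim N\le h(\rhobar)$.
\end{proof}

\section{Galois Cohomology and Auxiliary Primes}\label{Cohomology}

We first reduce the theorem to a bound for the strict Selmer group. We then use that group to choose primes at which the determinant cannot be deformed to first order.

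\subsection{The strict Selmer group}

\begin{lem}\label{Strict}
If $\rhobar$ is unramified outside $S$, then $\dim H^1(G_{F,S},V)\le\dim\Sel_S(V)+2|S_f|+2d$.
\end{lem}

\begin{proof}
The module $V$ is its own Cartier dual. By global reciprocity, the image of $H^1(G_{F,S},V)$ in $\bigoplus_{v\in S}H^1(G_v,V)$ is isotropic for a perfect pairing. The summands have dimension at most $2$ for $v|\infty$, at most $4+2d_v$ for $v|2$, and at most $4$ otherwise. Half of the total is at most $2|S_f|+2d$.
\end{proof}

For the rest of this section, the image $G$ of $\rhobar$ is non-solvable, and $S$ and $K_n$ are as in \S\ref{AuxLevel}. Since $G$ is simple and non-abelian, $M$ and $K_n$ are linearly disjoint over $F$.

\begin{lem}\label{Lift}
There is a subspace $H\subseteq H^1(G_{F,S},\Ad^0)$ with $\dim H\ge\dim\Sel_S(V)-1$ such that every $c\in H$ has the following properties.
\begin{enumerate}
\item For each $v\in S$, the restriction $c|_{G_v}$ comes from $H^1(G_v,Z)$.
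\item If $c\ne0$, then for every $n$ the image of $c$ in $H^1(G_{MK_n},W)$ is non-zero.
\end{enumerate}
\end{lem}

\begin{proof}
Since $W^G=0$ and $\Gal(MK_n/F)=G\times\Gal(K_n/F)$, the classes in $H^1(G_{F,S},W)$ that vanish on $G_{MK_n}$ are exactly those inflated from $H^1(G,W)$.

We have $\dim H^1(G,W)\le1$. Indeed, by Dickson's classification, $G\cong\SL_2(\F_{2^r})$ is generated by an element of order $2^r+1$ and an involution $\iota$ outside the normalizer of its torus. The value of a cocycle at $\iota$ lies in the line $\ker(1+\iota)$. So the cocycles form a space of dimension at most $3$, while the coboundaries form a space of dimension $2$.

Choose a subspace of $\Sel_S(W)$ of codimension at most $1$ that meets $H^1(G,W)$ trivially. The obstruction to lifting one of its elements to $\Ad^0$ lies in $H^2(G_{F,S},Z)$ and vanishes at every place of $S$. Since the $S$-class group is trivial, $H^2(G_{F,S},\mu_2)$ embeds in $\bigoplus_{v\in S}\mathrm{Br}(F_v)$, and so the obstruction is zero. Lift a basis, and let $H$ be the span of the lifts.
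\end{proof}

\subsection{Auxiliary primes}

Suppose that $\rhobar(g)$ has distinct eigenvalues. Then $\Ad^0=Z\oplus(g-1)\Ad^0$, and we write $z_g:\Ad^0\to Z=\F$ for the projection. For an auxiliary prime $q$, the formula
\[ z_q(c)=z_{\Frob_q}(c(\Frob_q)) \]
defines a linear form on $H$. The class $c|_{G_q}$ is represented by the unramified homomorphism $G_q\to Z$ that sends $\Frob_q$ to $z_q(c)$.

\begin{lem}\label{Primes}
For each $n\ge1$ there is a set $Q$ of auxiliary primes of level $n$ such that $(z_q)_{q\in Q}:H\to\F^Q$ is an isomorphism.
\end{lem}

\begin{proof}
It suffices to find, for each non-zero $c\in H$, an auxiliary prime $q$ of level $n$ with $z_q(c)\ne0$.

The restriction of $c$ to $G_{MK_n}$ is an equivariant homomorphism to $\Ad^0$. The $\F$-span of its image is a submodule that surjects onto the irreducible module $W$, by Lemma \ref{Lift}(2). We claim that this submodule is all of $\Ad^0$. Otherwise it is a $G$-stable complement to $Z$. Take $G=\SL_2(\F_{2^r})$. Stability under the diagonal torus forces the complement to be the space of antidiagonal matrices. But that space is not stable under $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and the claim follows.

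Choose $g\in G_{K_n}$ such that $\rhobar(g)$ has distinct eigenvalues. By the claim, there is $\tau\in G_{MK_n}$ with $z_g(c(\tau))\ne0$. We have $\rhobar(\tau g)=\rhobar(g)$ and $c(\tau g)=c(\tau)+c(g)$. So one of $z_g(c(g))$ and $z_{\tau g}(c(\tau g))$ is non-zero. The Chebotarev density theorem now gives $q$.
\end{proof}

\begin{prop}\label{Rigid}
Let $Q$ be as in Lemma \ref{Primes}. Let $\rho:G_{F,S\cup Q}\to\GL_2(\F[x]/(x^2))$ be a lift of $\rhobar$ whose determinant is trivial on $G_v$ for every $v\in S$. Then $\det\rho=1$.
\end{prop}

\begin{proof}
Write $\rho=(1+xc')\rhobar$ for a cocycle $c'$ with values in $\Ad$. Then $\det\rho=1+x\eta$, where $\eta=\tr c'$. Take $c\in H$, and form the cup product $c\cup c'$ using the trace pairing. Global reciprocity gives
\[ \sum_{v\in S\cup Q}\mathrm{inv}_v(c\cup c')=0. \]
At each place $v$ in this sum, $c|_{G_v}$ comes from a class $c_v\in H^1(G_v,Z)$, and so the local term is $\mathrm{inv}_v(c_v\cup\eta)$. For $v\in S$ this is zero by assumption. For $q\in Q$ it equals $z_q(c)\eta(\tau_q)$, where $\tau_q$ generates the tame inertia group at $q$. Hence
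\[ \sum_{q\in Q}z_q(c)\eta(\tau_q)=0\qquad\text{for all }c\in H. \]
By the choice of $Q$, the character $\eta$ is unramified at $Q$. It therefore factors through the $S$-class group, which is trivial.
\end{proof}

\section{Promodularity}\label{Promodularity}

We return to the dihedral setting of \S\ref{LocalRings}. The aim is to verify the hypotheses of Lemma \ref{Bezout} for the ring $R$ of \S\ref{GlobalRing}, and to show that its points are modular.

\subsection{The dihedral locus}

Choose a totally real biquadratic extension $F_1/F$ that is linearly disjoint from $M$ and in which $\fq$ splits completely. Let $F'$ be a totally real finite extension of $F_1$ that is linearly disjoint from $M$ over $F$. Put $L'=LF'$ and $d'=[F':\Q]$.

\begin{lem}\label{Brumer}
Consider the continuous homomorphisms $G_{L'}\to\Z_2$ on which the non-trivial element of $\Gal(L'/F')$ acts by $-1$, and which are trivial on the decomposition groups above $\fq$. They form a $\Z_2$-module of rank at most $d'-4$.
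\end{lem}

\begin{proof}
By class field theory, such a homomorphism is determined by its restriction to $(\cO_{L'}\otimes\Z_2)^\times$. Through the logarithm, this restriction is a linear form on the $(-1)$-eigenspace of $L'\otimes\Q_2$, which has dimension $d'$. The form vanishes on the logarithm of any element of $L'$ that is a unit outside $\fq$.

Put $L_1=LF_1$ and $\Gamma=\Gal(L_1/L)$. Let $\alpha\in L_1$ generate a positive power of a prime above $\fq$. Let $\overline{\alpha}$ be its conjugate over $F_1$, and put $\beta=\alpha/\overline{\alpha}$. Since $\fq$ splits completely in $L_1$, the four elements $\gamma\beta$ with $\gamma\in\Gamma$ are multiplicatively independent. Fix an embedding of $L_1$ in $\overline{\Q}_2$. By Brumer's theorem \cite{Brumer}, the logarithms of multiplicatively independent algebraic $2$-adic units are linearly independent over $\overline{\Q}$. Hence
\[ \det\big(\log(\gamma\gamma'\beta)\big)_{\gamma,\gamma'\in\Gamma}=\pm\prod_{\theta:\Gamma\to\{\pm1\}}\ \sum_{\gamma\in\Gamma}\theta(\gamma)\log(\gamma\beta)\ne0. \]
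So the logarithms of the $\gamma\beta$ span a four-dimensional subspace of the $(-1)$-eigenspace.
\end{proof}

We now recall the setting of \cite[\S\S4.1 and 4.4]{Allen}, over the field $F'$ and with determinant $\epsilon$. The degree $d'$ is even. At each $v|2$, the local degree is at least $4$ and $\rhobar$ is trivial. There is a set $\Sigma$ of places not dividing $2\infty$, of even cardinality, outside which $\rhobar$ is unramified away from $2\infty$. Finally, $\rhobar|_{G_{F'}}$ is lifted by a nearly ordinary eigenform that is an unramified twist of Steinberg at $\Sigma$, is unramified at the other finite places not above $2$, and has pro-$2$ Iwahori level above $2$.

To these data Allen attaches a nearly ordinary deformation ring $\overline{R}$, with variable weight and with Steinberg conditions at $\Sigma$. It surjects onto a nearly ordinary Hecke algebra $\T^{\mathrm{no}}$, which is finite over the Iwasawa algebra of weights \cite[Corollary 2.3.4]{Allen}.

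\begin{prop}\label{ProMod}
If $\Sigma$ contains the places above $\fq$, then every prime of $\overline{R}$ is the pullback of a prime of $\T^{\mathrm{no}}$.
\end{prop}

\begin{proof}
This is the conclusion of \cite[Proposition 4.4.3]{Allen}, which is proved there under two further hypotheses on $L'/F'$. Those hypotheses are used only in \cite[Lemma 4.4.1(2)]{Allen}. That lemma asserts that if $\mathfrak{Q}$ is a prime of $\T^{\mathrm{no}}$ containing $2$, with $\dim\T^{\mathrm{no}}/\mathfrak{Q}\ge d'-3$, then the associated representation $\rho_{\mathfrak{Q}}$ is not dihedral. It is enough to prove this assertion in our situation.

Let $A$ be the image in $\T^{\mathrm{no}}/\mathfrak{Q}$ of the unrestricted deformation ring. As shown in the proof of that lemma, $\dim A\ge d'-3$. Suppose that $\rho_{\mathfrak{Q}}$ is dihedral. Let $\mathcal{G}$ be the Galois group of the maximal abelian pro-$2$ extension of $L'$ with the allowed ramification on which the non-trivial element of $\Gal(L'/F')$ acts by $-1$. By the proof of \cite[Lemma 1.7.8]{Allen}, $A$ is a quotient of $\F[[\mathcal{G}]]$, and $\rho_{\mathfrak{Q}}$ is induced from $\chibar\Theta$, where $\Theta:\mathcal{G}\to A^\times$ is the tautological character.

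Let $w$ be a place of $F'$ above $\fq$. It splits in $L'$, and $\chibar$ is trivial on $G_w$. The Steinberg condition in characteristic $2$ gives $\tr\rho_{\mathfrak{Q}}=0$ on $G_w$, that is, $\Theta+\Theta^{-1}=0$ on $G_w$. Since $A$ is a domain of characteristic $2$, it follows that $\Theta$ is trivial on $G_w$. So $\Theta$ factors through the quotient of $\mathcal{G}$ by the decomposition groups above $\fq$. Lemma \ref{Brumer} then gives $\dim A\le d'-4$, a contradiction.
\end{proof}

\subsection{The points of the deformation ring}

\begin{prop}\label{Points}
\begin{enumerate}
\item The ring $R$ is finite over $\cO$.
\item Every $\overline{\Q}_2$-point of $R$ comes from a cuspidal automorphic representation of $\GL_2(\A_F)$ with parallel weight $2$ and trivial central character.
\item The ring $R[1/2]$ is reduced.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho$ be a point of $R$ with values in $A$, where $A$ is either the ring of integers of a finite extension of $E$ or a ring $\F'[[t]]$ with $\F'$ finite. After a finite extension of $A$, at each $v|2$ it has a stable line whose quotient character agrees with $\chi_v$ on inertia. At a finite place not above $2$, the action of inertia is quasi-unipotent. In particular, this action has finite image when $A$ has characteristic $2$.

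We may therefore choose a solvable totally real extension $F'/F$ as above, with the following properties.
\begin{itemize}
\item[-] At each place above $2$, the local degree is at least $4$, the representation $\rhobar$ is trivial, and the quotient character of $\rho$ is unramified.
\item[-] There is a set $\Sigma$ of even cardinality, containing the places above $\fq$, such that $\rho|_{G_{F'}}$ is unramified outside $\Sigma$ and the places dividing $2\infty$.
\item[-] At each $w\in\Sigma$, the restriction of $\rho$ satisfies the Steinberg condition of \cite[Proposition 1.5.4]{Allen} for the trivial character.
\end{itemize}
In characteristic $2$ we take $\Sigma$ to be the set of places above $\fq$. The last property holds at these places because it holds for the characteristic zero points of the reduced flat ring $R_\fq$.

By \cite[Lemma 5.1.2 and Proposition 5.1.8]{Allen}, after a further solvable base change there is an eigenform as required in Proposition \ref{ProMod}, with parallel weight $2$ and trivial central character. Then $\rho|_{G_{F'}}$ and its quotient characters define a point of $\overline{R}$. By Proposition \ref{ProMod}, this point factors through $\T^{\mathrm{no}}$.

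Suppose that $A=\F'[[t]]$. The quotient characters are unramified, so the Iwasawa algebra of weights maps into $\F'$. Since $\T^{\mathrm{no}}$ is finite over that algebra, it also maps into $\F'$. Thus $\rho|_{G_{F'}}$ is the trivial deformation, and $\rho$ has finite image. Its traces then lie in $\F'$. The ring $R$ is topologically generated by traces, so $R\to\F'[[t]]$ factors through $\F'$. It follows that $R/\varpi$ has dimension zero, which proves (1).

Suppose that $A$ has characteristic zero. Then our point of $\T^{\mathrm{no}}$ is arithmetic of weight $2$. As at the end of the proof of \cite[Theorem 5.2.1]{Allen}, Hida's control theorem shows that $\rho|_{G_{F'}}$ is modular, and solvable descent shows that $\rho\cong\rho_\pi$ for some $\pi$. This proves (2).

By local--global compatibility and genericity, $\pi_\fq$ is Steinberg. So $\pi$ does not have complex multiplication. A tangent vector to $R[1/2]$ at $\rho$ lifts to $\mathcal{L}_v[1/2]$ for each $v|2$, and hence is potentially semistable at $v$. It thus gives a class in $H^1(G_{F,S},\Ad\,\rho_\pi)$ that lies in $H^1_g$ at every finite place. Since $\pi$ is generic, the local groups $H^1_g$ and $H^1_f$ agree, cf.\ \cite[\S1]{NT}. Newton and Thorne \cite[Theorem B]{NT} prove that $H^1_f(F,\Ad\,\rho_\pi)=0$ for every non-CM regular algebraic $\pi$ and every prime, including $2$. So the tangent vector is zero, which proves (3).
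\end{proof}

\section{The Main Theorem}\label{Main}

We treat the two cases of the theorem in turn, and then deduce the corollaries.

\subsection{The non-solvable case}

The following inequality is the precise form of the principle stated in the introduction.

\begin{prop}\label{Key}
Let $\rhobar$ be as in part (1) of the theorem, and assume that $d$ is even. Let $S'$ be the set of places dividing $2\fn v_0\infty$. Then
\[ 2^{\,\dim\Sel_{S'}(V)-1}\le h(\rhobar). \]
\end{prop}

\begin{proof}
The Hilbert class field of $F$ is linearly disjoint from $M$. So every ideal class contains a prime $v\notin S'$ at which $\rhobar(\Frob_v)$ has distinct eigenvalues. At such a prime we have $H^1(G_v,V)=0$. We may therefore add such primes to $S'$ until the $S'$-class group is trivial, without shrinking the strict Selmer group.

Let $H$ be as in Lemma \ref{Lift} for this enlarged set, and put $s=\dim H$. For each $n$, take $Q$ as in Lemma \ref{Primes}, so that $\F[\Delta_Q]\cong\Lambda_n$. An $\cO$-algebra homomorphism $\T_\fm\to\F[x]/(x^2)$ carries $\rho_Q$ to a lift of $\rhobar$ whose determinant is the image of $\Psi$. By Proposition \ref{Rigid}, this determinant is trivial. Since $\Psi$ is surjective, the homomorphism is trivial on $\Delta_Q$. Hence the augmentation ideal of $\F[\Delta_Q]$ maps into the square of the maximal ideal of $\T_\fm/\varpi$.

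Now apply Lemma \ref{Patch} to the module $M_Q$ of Proposition \ref{Free} and the image of $\T_\fm$ in its endomorphism ring. This gives $2^s\le h(\rhobar)$.
\end{proof}

\subsubsection{Proof of part (1)}

Suppose first that $d$ is even. By Proposition \ref{Key} and Lemma \ref{Count}(2),
\[ \dim\Sel_{S'}(V)\le2+d\log_2\tfrac32+\tfrac32\log_2D_F+\log_2\Nm\fn+\omega\log_2\tfrac43. \]
We have $|S'_f|\le\omega+d+1$, and $H^1(G_{F,S},V)$ embeds in $H^1(G_{F,S'},V)$. Lemma \ref{Strict} therefore gives
\[ \dim H^1(G_{F,S},V)\le\tfrac32\log_2D_F+\log_2\Nm\fn+3\omega+5d+4. \]

If $d$ is odd, we pass to $F(\sqrt5)$, which has degree $2d$ and discriminant at most $5^dD_F^2$. The image of $\rhobar$ does not change, so restriction is injective on $H^1$. The conductor of the base change of $\pi$ divides $\fn\cO_{F(\sqrt5)}$ away from $2$. This ideal has norm $\Nm\fn^2$ and at most $2\omega$ prime factors. The bound for even degree now gives the result, since $\frac32\log_25+10<14$. \qed

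\subsection{The dihedral case}

Call a quantity \emph{polynomially bounded} if it is at most $(2d^dD_F\Nm\fn)^C$ for an absolute constant $C$. We need to reach the setting of \S\ref{LocalRings} at polynomially bounded cost.

\begin{lem}\label{Quadratic}
There is a totally real quadratic extension of $F$ that is different from $L$, is inert at every $v|2$, and has polynomially bounded discriminant.
\end{lem}

\begin{proof}
We can choose a residue class modulo $24\cO_F$ such that, for every $a$ in it, $F(\sqrt a)$ is inert at each $v|2$ and differs from $L$ at $v_0$. The dual of the lattice $\cO_F\subset\mathbb{R}^d$ is the inverse different. Its non-zero vectors have length at least $\sqrt d\,D_F^{-1/d}$, by the inequality of arithmetic and geometric means.

By \cite{Banaszczyk}, the covering radius of a lattice of rank $d$ times the minimum of its dual is at most $d/2$. So the covering radius of $24\cO_F$ is at most $r=12\sqrt d\,D_F^{1/d}$. Choose $a$ in our residue class within distance $r$ of $(2r,\dots,2r)$. Then $a$ is totally positive and its norm is at most $(36\sqrt d)^dD_F$.
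\end{proof}

An irreducible two-dimensional mod $2$ representation of a $2$-adic field is induced from the unramified quadratic extension. So, after replacing $F$ by the field of Lemma \ref{Quadratic}, we may assume that $d$ is even and that $\rhobar|_{G_v}$ is reducible for all $v|2$. The representation $\rhobar$ stays irreducible, and hence restriction is injective on $H^1$.

\begin{lem}\label{SmallPrime}
There is a prime $\fq\nmid6$ of polynomially bounded norm that splits completely in $M$.
\end{lem}

\begin{proof}
We use the following consequence of \cite[Theorem 1.1]{TZ}. Let $M'/F$ be a Galois extension that is abelian over an intermediate field $L$, and put $m=[L:\Q]$. Let $\mathcal{Q}$ be the largest norm of the conductor of a character of $\Gal(M'/L)$. Then some prime of $F$ of degree one splits completely in $M'$ and has norm at most $(2m^mD_L\mathcal{Q})^C$, for an absolute constant $C$.

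Take $M'=M(\zeta_5)$. The discriminant of $L/F$ divides $8\fn$. The character $\chibar$ is tame above $2$. Away from $2$, the representation induced from its Teichm\"uller lift has the same ramified places and Swan conductors as $\rhobar$. So $D_L$ and $\mathcal{Q}$ are polynomially bounded. The resulting prime either divides $5$ or has prime norm congruent to $1$ modulo $5$. In particular, it does not divide $6$.
\end{proof}

\subsubsection{Proof of part (2)}

Let $S'=S\cup\{v_0,\fq\}$, and form the ring $R$ of \S\ref{GlobalRing} for this set. By Propositions \ref{Presentation} and \ref{Points} and Lemma \ref{Bezout}, the ring $R$ has at least
\[ 2^{\,\dim\Sel_{S'}(V)-6d-3} \]
points with values in $\overline{\Q}_2$. They have distinct traces, so they come from distinct cuspidal representations of parallel weight $2$ and trivial central character.

Each of these representations has tame inertial type above $2$. At the other finite places it has the same Swan conductor as $\rhobar$. So its conductor divides
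\[ \fa=\fn\prod_{v\in S'_f}v^2, \]
and the norm of $\fa$ is polynomially bounded. By the Jacquet--Langlands correspondence, the number of such representations is at most $|X(U(\fa))|$. This is polynomially bounded by Lemma \ref{Count}(2). Taking logarithms and applying Lemma \ref{Strict} completes the proof. \qed

\subsection{Applications to abelian varieties and class groups}\label{Applications}

\subsubsection{Proof of Corollary A}

Let $\pi$ be the automorphic representation attached to $A$ and $\lambda$, and let $\mathfrak{c}$ be its conductor. Local--global compatibility gives $\mathfrak{f}_A=\mathfrak{c}^g$. So $\mathbf{N}=N_0^g$, where $N_0=D_F^2\Nm\mathfrak{c}$. Let $\fn$ be the part of $\mathfrak{c}$ prime to $2$.

Since $K$ is totally real, the determinant of the $\lambda$-adic Tate module is $\epsilon$. Thus $\rhobar=A[\lambda]\otimes\overline{\F}_2$ has trivial determinant. The Kummer sequence gives
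\[ \rank A(F)\le g\dim H^1(G_{F,S},\rhobar). \]
We also have $N_0\ge11$. For $F=\Q$ this holds because there are no cusp forms of weight $2$ on $\Gamma_0(N)$ with $N<11$. For $F\ne\Q$ it holds because $D_F\ge5$.

Minkowski's bound gives $d\le1+\frac12\log_2D_F$, and clearly $\omega\le\log_3\Nm\fn$. The bound in part (1) of the theorem is therefore at most
\[ 10\log_2D_F+5.79\log_2\Nm\fn+18\le\Big(5.79+\frac{18}{\log_211}\Big)\log_2N_0\le11\log_2N_0. \]
This proves (1), and it proves (2) when the image is non-solvable. The remaining case of (2) follows from part (2) of the theorem. \qed

\subsubsection{Proof of Corollary B}

Put $G=\Gal(M/F)$. By class field theory and the inflation--restriction sequence,
\[ \dim\Hom_G(\mathrm{Cl}(M),V)\le\dim H^1(G_{F,S},V)+\dim H^2(G,V). \]
By \cite{GKKL}, every faithful irreducible module $V$ for a finite group $G$ satisfies $\dim H^2(G,V)\le18.5\dim V$. \qed

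\end{document}
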